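\documentclass{article}
\usepackage{amsmath,amssymb,algorithm,algorithmic,float}
\usepackage[authoryear]{natbib}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Wi}{\mathcal{W}}

\title{White Noise Equivalence for Stationary Multivariate Time Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a stationary Gaussian vector time series with unknown spectral density matrix $f$ is asymptotically equivalent, in Le Cam's sense, to a signal $\Phi(f)$ observed in Gaussian white noise. For a smooth injective transformation $\Phi$ and H\"older smoothness $s$, equivalence holds if and only if $s>1/2$ and $\Phi$ is an isometry for the affine-invariant metric on positive definite matrices. By Nash's embedding theorem, such a transformation exists in every dimension. For two or more series it needs more coordinates than the spectral matrix has parameters, so neither the matrix logarithm nor any Cholesky parametrization qualifies. The proof is constructive. It combines an autoregressive approximation of diverging order with a dyadic transformation of the periodogram matrices. For a single series, this gives on H\"older classes the explicit equivalence maps that were left open by Golubev, Nussbaum and Zhou (2010).
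\end{abstract}

\section{Introduction}\label{sec1}

Nonparametric spectral analysis of a single time series is commonly treated as a regression problem for the logarithm of the spectral density. The logarithm makes the variance of the periodogram constant, so that methods designed for a signal in white noise become available. For several series there is no agreed substitute. Proposals include smoothing a Cholesky factor of the spectral matrix \citep{DG04} and working intrinsically on the manifold of positive definite matrices \citep{CvS21}. This raises the question whether any transformation turns multivariate spectral analysis into a problem with a signal in white noise.

The question has a precise meaning in Le Cam's theory of experiments. White noise limits were established by \cite{BL96} for regression, by \cite{N96} for density estimation, and by \cite{GN98} for regression in one-parameter exponential families. The closest earlier work is \cite{GNZ10}. They showed that a scalar stationary Gaussian sample of smoothness above $1/2$ is asymptotically equivalent to independent Gaussian scale observations, and to white noise with the log-spectral density as drift. \cite{BMR24} treated scalar locally stationary processes. A different comparison is due to \cite{CGR04}, who proved that Whittle's measure is contiguous to the law of a Gaussian series.

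These results leave two problems open. First, they do not provide a white noise model for vector time series. The obstacle is geometric: a variance-stabilizing reparametrization of a vector parameter need not exist \citep{H73}, and for a covariance matrix it does not. Second, the proofs of \cite{GNZ10} are nonconstructive. These authors pose the problem of finding explicit maps that carry inference from one model to the other. We solve both problems on H\"older classes.

Our first tool is an autoregressive approximation whose order grows with the sample size. A series observed on an interval differs from its circular version mainly near the two ends. This difference does not vanish in total variation, but a random rotation of the time axis hides it. After the spectral density has been replaced by an autoregressive one, the likelihood ratios of well separated rotations are exactly independent, and a law of large numbers applies.

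The second tool deals with the curvature of the parameter space. We embed the positive definite matrices isometrically in a Euclidean space of higher dimension. We then merge neighbouring periodogram matrices along a dyadic tree. Each merger yields one Gaussian vector, which we place in the tangent space of the embedded manifold at the pooled estimate. The normal directions are filled with independent noise. The error of a merger is of the order of the local oscillation of $f$, up to logarithms, and these errors are summable when $s>1/2$.

Several ingredients have earlier sources. Autoregressions of diverging order are classical in spectral analysis \citep{B74}. Cutting a stationary sample out of a slightly longer circular one is taken from \cite{GNZ10}. Hiding artificial observations at a random position is related to sample amplification \citep{AGSV20}. Dyadic quantile transformations go back to \cite{KMT75}, and \cite{BCLZ04} used them as equivalence maps for density estimation.

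Section~\ref{sec2} introduces the model and the autoregressive approximation. Section~\ref{sec3} defines the white noise experiment and the equivalence maps, and Section~\ref{sec4} states the results. All proofs are in the supplemental material.

\section{Autoregressive approximation of stationary time series}\label{sec2}

\textbf{Convention}: The dimension $p\ge1$ is fixed. We write $\HH$ for the real vector space of Hermitian $p\times p$ matrices, with inner product $\langle X,Y\rangle=\tr(XY)$ and dimension $p^2$, and $\HH_+$ for its positive definite cone. We put $\mathcal K(M)=\{A\in\HH: M^{-1}I\le A\le MI\}$. Square roots of matrices are Hermitian, and $|\cdot|$ is the Euclidean or Frobenius norm. The complex Wishart law $\Wi(\nu,A)$ is the law of $\sum_{j\le\nu}z_jz_j^*$ for independent circular complex normal vectors $z_j\sim CN(0,A)$. Total variation and Hellinger distance are denoted by $\TV$ and $H$, where $H^2(P,Q)=\int(\sqrt{\dee P}-\sqrt{\dee Q})^2$. Thus $\TV\le H$ and $H^2\le2\TV$. Constants $c,C>0$, and those implied by $O(\cdot)$, depend only on $p$, on $s$ and $M$ in Assumption~\ref{ass1}, and on the map $\Phi$ of Section~\ref{sec3}. We set $\ell=\log n$ and always take $n$ sufficiently large.

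Let $X_1,\ldots,X_n$ be observations of a centered stationary Gaussian process in $\RR^p$, with spectral density
$$
f(\omega)=\sum_{h\in\mathbb Z}\Gamma_he^{-ih\omega},\qquad \Gamma_h=\EE[X_{t+h}X_t^\top].
$$

\begin{assumption}\label{ass1}
For some $s\in(0,1)$ and $M>1$, the function $f$ belongs to the class $\mathcal F(s,M)$ of $2\pi$-periodic maps $f:\RR\to\mathcal K(M)$ with $f(-\omega)=\overline{f(\omega)}$ and $|f(\omega)-f(\omega')|\le M|\omega-\omega'|^s$.
\end{assumption}

Smoother classes are contained in one of these, so the restriction $s<1$ loses nothing for positive results. The sample has law $P_f=N(0,T_n(f))$, where $T_n(f)=(\Gamma_{t-u})_{t,u\le n}$. We write $\mathcal E_n=(P_f)_{f\in\mathcal F(s,M)}$.

With $\omega_j=2\pi j/n$, let $C_n(f)$ be the block circulant matrix with blocks $n^{-1}\sum_{j=0}^{n-1}f(\omega_j)e^{i(t-u)\omega_j}$. The \emph{circular model} is $P_f^\circ=N(0,C_n(f))$. The Fourier coefficients of a sample $y$ are $d_j=n^{-1/2}\sum_ty_te^{-it\omega_j}$. Under $P_f^\circ$ they are independent for $0\le j\le n/2$, and
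$$
d_j\sim CN(0,f(\omega_j)),\qquad 1\le j\le m:=\lfloor (n-1)/2\rfloor .
$$
The remaining ones, $d_0$ and (for even $n$) $d_{n/2}$, are real normal with covariances $f(0)$ and $f(\pi)$. This is Whittle's model. The matrices $T_n(f)$ and $C_n(f)$ both have their spectrum in $[M^{-1},M]$.

Let $\psi_k$ be the Fej\'er mean of degree $k$ of $f^{-1}$. Then $g_k=\psi_k^{-1}$ is the spectral density of a vector autoregression of order at most $k$. It takes values in $\mathcal K(M)$, and Lemma~\ref{lemC1}(a) gives $\sup|f-g_k|\le Ck^{-s}$. Hence
\begin{equation}\label{ar}
|C_n(f)-C_n(g_k)|\le C\sqrt n\,k^{-s},\qquad C_n(g_k)^{-1}=C_n(\psi_k).
\end{equation}
For $s>1/2$, the error in \eqref{ar} tends to zero for an order $k=n^b$ with $b<1$. At the same time, the precision matrix $C_n(\psi_k)$ vanishes between time points at cyclic distance larger than $k$. These are the two properties that we need.

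\section{The white noise model and the equivalence maps}\label{sec3}

\subsection{The white noise experiment}

For a smooth map $\Phi:\HH_+\to\RR^K$, let $Q_f$ be the law of
\begin{equation}\label{wn}
\dee Z(\omega)=\Phi(f(\omega))\,\dee\omega+\sqrt{2\pi/n}\,\dee W(\omega),\qquad \omega\in[0,\pi],
\end{equation}
where $W$ is a standard Brownian motion in $\RR^K$. Put $\mathcal G_n^\Phi=(Q_f)_{f\in\mathcal F(s,M)}$. The deficiency of $\mathcal E_n$ with respect to $\mathcal G_n^\Phi$ is $\inf_{\mathsf K}\sup_f\TV(\mathsf KP_f,Q_f)$, where $\mathsf K$ ranges over Markov kernels. The Le Cam distance $\Delta(\mathcal E_n,\mathcal G_n^\Phi)$ is the larger of the two deficiencies.

We call $\Phi$ \emph{isometric} if
\begin{equation}\label{iso}
|D\Phi(A)X|^2=\tr(A^{-1}XA^{-1}X)\qquad\text{for all }A\in\HH_+,\ X\in\HH .
\end{equation}
The right-hand side is the affine-invariant metric, which is the Fisher information of $CN(0,A)$. Condition \eqref{iso} says that
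$$
U(A):\HH\to\RR^K,\qquad U(A)X=D\Phi(A)[A^{1/2}XA^{1/2}],
$$
is a linear isometry. We write $\Pi(A)=I-U(A)U(A)^\top$ for the projection onto the normal space. In the rest of this section, $\Phi$ is injective and isometric.

\subsection{Merging and splitting periodogram matrices}\label{sec32}

Halve $\{1,\ldots,m\}$ repeatedly, splitting each block $J$ into consecutive blocks $J',J''$ whose sizes differ by at most one. At depth $d$ there are $2^d$ blocks, of sizes $\nu_J\asymp n2^{-d}$. We use the depths from
$$
d_-=\lfloor\log_2(\sqrt n/\ell^4)\rfloor\qquad\text{to}\qquad d_+=\lfloor\log_2(m/\ell^8)\rfloor .
$$
For a given block, abbreviate $\nu=\nu_J$, $\nu'=\nu_{J'}$, $\nu''=\nu_{J''}$ and $\sigma=\sigma_J=(\nu'\nu''/\nu)^{1/2}$. Given $G',G''\in\HH_+$, define
\begin{equation}\label{Y}
G=G'+G'',\qquad Y=\frac{\nu}{\sigma}\Big(G^{-1/2}G'G^{-1/2}-\frac{\nu'}{\nu}I\Big).
\end{equation}
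Suppose that $G'\sim\Wi(\nu',A)$ and $G''\sim\Wi(\nu'',A)$ are independent. Then $Y$ is independent of $G$ and has a rescaled matrix beta law that does not involve $A$ (Lemma~\ref{lemB2}). Fix an orthonormal basis of $\HH$. Let $\tau_J$ be the Knothe--Rosenblatt map from this law to $N(0,I)$, that is, the successive conditional quantile transformation of the coordinates.

To \emph{merge} $G'$ and $G''$, draw an independent $\xi\sim N(0,I_K)$ and return $G$ together with
\begin{equation}\label{merge}
\eta=U(G/\nu)\,\tau_J(Y)+\Pi(G/\nu)\,\xi .
\end{equation}
To \emph{split} a pair $(G,\eta)$, compute $Y=\tau_J^{-1}(U(G/\nu)^\top\eta)$ and solve \eqref{Y} for $G'$ and $G''$. Splitting undoes merging.

On the Gaussian side, the corresponding operation is the linear bijection
\begin{equation}\label{haar}
Z_J=\frac{\nu'Z_{J'}+\nu''Z_{J''}}{\nu},\qquad \eta_J=\sigma(Z_{J'}-Z_{J''}).
\end{equation}

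\subsection{Algorithms}

Let $L=\lceil\sqrt{\ell}\,\rceil$. A \emph{random rotation} of a finite sequence is a uniformly distributed cyclic shift. For a block $J$, put $\Omega_J=\bigcup_{j\in J}((j-1)\pi/m,\,j\pi/m]$.

\begin{algorithm}[H]
\caption{From the time series to white noise}\label{alg1}
\begin{algorithmic}[1]
\STATE Compute $G_J=\sum_{j\in J}d_jd_j^*$ for the blocks of depth $d_+$.
\STATE For $d=d_+-1,\ldots,d_-$ and each $J$ of depth $d$, merge $G_{J'}$ and $G_{J''}$ into $(G_J,\eta_J)$.
\STATE For each $J$ of depth $d_-$, set $Z_J=\Phi(G_J/\nu_J)+\nu_J^{-1/2}\Pi(G_J/\nu_J)\xi_J$ with independent $\xi_J\sim N(0,I_K)$.
\STATE Invert \eqref{haar} repeatedly to obtain $Z_J$ at depth $d_+$. Let $z$ be the step function equal to $Z_J$ on $\Omega_J$.
\STATE Let $B$ consist of independent $K$-dimensional Brownian bridges on these intervals $\Omega_J$. Return $\sqrt{2m/n}\,\{\int_0^\omega z+\sqrt{\pi/m}\,B(\omega)\}$, $\omega\in[0,\pi]$.
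\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{From white noise to the time series}\label{alg2}
\begin{algorithmic}[1]
\STATE For $J$ of depth $d_+$, set $Z_J=\sqrt{n/(2m)}\,|\Omega_J|^{-1}\int_{\Omega_J}\dee Z$. Apply \eqref{haar} up to depth $d_-$.
\STATE For $J$ of depth $d_-$, set $G_J=\nu_Ja_J$, where $a_J$ is a measurably chosen minimizer of $|Z_J-\Phi(a)|$ over $\mathcal K(2M)$.
\STATE Split the pairs $(G_J,\eta_J)$ successively down to depth $d_+$.
\STATE For $J$ of depth $d_+$, let $(d_j)_{j\in J}$ be the columns of $G_J^{1/2}O_J$. The $O_J$ are independent and uniform among complex $p\times\nu_J$ matrices with orthonormal rows.
\STATE Draw $d_0$ from $N(0,\mathrm{Re}\,G_J/\nu_J)$, with $J$ the first block of depth $d_-$. If $n$ is even, draw $d_{n/2}$ likewise from the last block. Put $d_{n-j}=\overline{d_j}$ and invert the Fourier transform.
\STATE Append $L$ independent $N(0,I_p)$ vectors, apply a random rotation, and return the first $n$ vectors.
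\end{algorithmic}
\end{algorithm}

Neither algorithm uses $s$. For $p=1$ one can take $K=1$ and $\Phi=\log$. Then $U=1$, $\Pi=0$, and $\tau_J$ is the normal score of a beta variable.

\section{Main results}\label{sec4}

\subsection{Circular approximation}

We first justify the passage between the sample and the circular model.

\begin{proposition}\label{prop1}
Let $s>1/2$. The following hold uniformly over $f\in\mathcal F(s,M)$.
\begin{itemize}
\item[(a)] The law of a randomly rotated sample from $P_f$ is within $o(1)$ of $P_f^\circ$ in total variation.
\item[(b)] Step 6 of Algorithm~\ref{alg2}, applied to a sample from $P_f^\circ$, gives a law within $o(1)$ of $P_f$ in total variation.
\end{itemize}
\end{proposition}

Rotations leave the matrices $d_jd_j^*$ unchanged. By part (a), the joint law of all periodogram matrices is therefore close to their law in Whittle's model. This is why Algorithm~\ref{alg1} needs no rotation step.

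\subsection{White noise approximation}

\begin{theorem}\label{thm1}
Let $s>1/2$, and let $\Phi$ be smooth, injective and isometric. Denote by $\mathsf K_1$ and $\mathsf K_2$ the Markov kernels defined by Algorithms~\ref{alg1} and \ref{alg2}. Then
$$
\sup_{f\in\mathcal F(s,M)}\big\{\TV(\mathsf K_1P_f,Q_f)+\TV(\mathsf K_2Q_f,P_f)\big\}\longrightarrow0 .
$$
\end{theorem}

Thus any procedure for \eqref{wn}, applied to the output of Algorithm~\ref{alg1}, keeps its risk up to $o(1)$. This holds uniformly over $f$ and over all losses bounded by one. Algorithm~\ref{alg2} transfers procedures in the opposite direction.

For $p=1$ and $\Phi=\log$, model \eqref{wn} is the white noise model of \cite{GNZ10}, folded onto $[0,\pi]$ and with a different normalization of $f$. Theorem~\ref{thm1} then supplies the explicit maps that they asked for. We work on H\"older balls, as \cite{GN98} do, and we do not treat the larger Sobolev and Besov classes of \cite{GNZ10}.

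\subsection{Necessity of the conditions}

Neither the smoothness condition nor the isometry condition can be relaxed.

\begin{theorem}\label{thm2}
Let $s\in(0,1)$, and let $\Phi:\HH_+\to\RR^K$ be smooth. If $\Delta(\mathcal E_n,\mathcal G_n^\Phi)\to0$ for every $M>1$, then $\Phi$ is isometric and $s>1/2$.
\end{theorem}

\begin{corollary}\label{cor1}
For every $p$, there are $K$ and a smooth $\Phi:\HH_+\to\RR^K$ such that $\Delta(\mathcal E_n,\mathcal G_n^\Phi)\to0$ for all $s>1/2$ and $M>1$. If $p\ge2$, then every such $\Phi$ has $K>p^2$.
\end{corollary}

In particular, for $p\ge2$ there is no equivalent model of the form \eqref{wn} whose drift is the matrix logarithm, a Cholesky factor, or any other smooth reparametrization of $f(\omega)$. For these $p$, the map $\Phi$ comes from Nash's theorem and is not given in closed form. The algorithms are explicit in terms of $\Phi$. We do not determine the smallest possible $K$.

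\clearpage
\appendix
\section*{Supplemental Material}

\section{Technical proofs of main results}

For a block $J$ of depth $d\in[d_-,d_+]$, put
$$
A_J=\frac1{\nu_J}\sum_{j\in J}f(\omega_j),\qquad \Phi_J=\frac1{\nu_J}\sum_{j\in J}\Phi(f(\omega_j)),\qquad u_d=2^{-ds},
$$
and, for $d<d_+$, $\mu_J=\sigma_J(\Phi_{J'}-\Phi_{J''})$. Then $A_J\in\mathcal K(M)$, and $f(\omega_j)=A_J+O(u_d)$ for $j\in J$. The linear term cancels in a Taylor expansion around $A_J$, so
\begin{equation}\label{avg}
\Phi_J=\Phi(A_J)+O(u_d^2).
\end{equation}
For $s>1/2$, there is $\kappa>0$ such that
\begin{equation}\label{small}
\nu_J\ge c\ell^8,\qquad \sqrt{\nu_J}\,u_d\le C\sqrt n\,2^{-d_-(s+1/2)}\le n^{-\kappa}.
\end{equation}

\noindent\textbf{Proof of Proposition~\ref{prop1}.}
Let $f_k$ be the Fej\'er mean of degree $k$ of $f$, and write $D_n=T_n-C_n$. This is a linear function of the symbol. For any continuous symbol $g$, Parseval's identity gives $|T_n(g)|,|C_n(g)|\le\sqrt n\sup|g|$.

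Suppose that $g$ is a trigonometric polynomial of degree $k\le n/4$, with coefficients $g_h$. Then $D_n(g)$ has nonzero blocks only where $|t-u|\ge n-k$, and $-g_h$ occurs in exactly $|h|$ positions. Hence $|D_n(g)|\le\sqrt k\sup|g|$.

Decompose $f-f_L$ into the differences $f_{2^{i+1}L}-f_{2^iL}$ with $2^{i+1}L\le n/4$, and a remainder of uniform norm $O(n^{-s})$. Lemma~\ref{lemC1}(a) gives
\begin{equation}\label{corner}
|D_n(f-f_L)|\le C\sum_{i\ge0}(2^iL)^{1/2-s}+Cn^{1/2-s}\le CL^{1/2-s}.
\end{equation}
The same bound holds with $n$ replaced by $N=n+L$.

(a) We have $T_n(f)=C_n(f)+D_n(f_L)+D_n(f-f_L)$. The second term is supported on a cyclic interval of length $2L$, and the third has norm $o(1)$. Lemma~\ref{lemB1} applies.

(b) After the $L$ vectors have been appended, the covariance matrix is $\Sigma=\mathrm{diag}(C_n(f),I)$. With $g=f-f_L$, write $\Sigma=C_N(f)+E+R$, where
\begin{align*}
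E&=\mathrm{diag}(C_n(f_L),I)-C_N(f_L),\\
R&=-\mathrm{diag}(D_n(g),0)+\{\mathrm{diag}(T_n(g),0)-T_N(g)\}+D_N(g).
\end{align*}
The block rows of $E$ with index $L<t\le n-L$ vanish. By symmetry, $E$ is supported on a cyclic interval of length $3L$.

The matrix in braces consists of $L$ block rows and $L$ block columns of $T_N(g)$. Each of them has norm at most $\sup|g|\le CL^{-s}$. Together with \eqref{corner}, this gives $|R|\le CL^{1/2-s}$. By Lemma~\ref{lemB1}, the rotated sequence has a law within $o(1)$ of $N(0,C_N(f))$.

Finally, the leading $n\times n$ block of $C_N(f)$ differs from $T_n(f)$ by the corresponding block of $-D_N(f)$. The matrix $D_N(f_L)$ vanishes there, because its entries require $|t-u|\ge N-L=n$. The difference thus has norm at most $|D_N(g)|=o(1)$, and Lemma~\ref{lemC1}(b) completes the proof. $\hfill\square$

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm1}.}
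All bounds are uniform in $f$. Let $\mathsf W_f=\bigotimes_J\Wi(\nu_J,A_J)$, where $J$ runs over the blocks of depth $d_+$.

\emph{Step 1: binning.} In the circular model, replace $f(\omega_j)$ by $A_J$ for $j\in J$, where $J$ has depth $d_+$. The Kullback--Leibler divergence caused by this change is at most
\begin{equation}\label{bin}
Cnu_{d_+}^2\le Cn^{1-2s}\ell^{16}=o(1).
\end{equation}
By Proposition~\ref{prop1}(a), the output of step 1 of Algorithm~\ref{alg1} therefore has a law within $o(1)$ of $\mathsf W_f$. We may assume that its law is $\mathsf W_f$.

\emph{Step 2: merging.} For $d_-\le d\le d_+$, let $\mathsf M_d$ be the law of the following independent variables:
$$
G_J\sim\Wi(\nu_J,A_J)\ \text{at depth }d,\qquad \eta_J\sim N(\mu_J,I_K)\ \text{at depths }d,\ldots,d_+-1 .
$$
Thus $\mathsf M_{d_+}=\mathsf W_f$. Squared Hellinger distance is subadditive over independent components. By Lemma~\ref{lemB3}, the mergers at depth $d$ send $\mathsf M_{d+1}$ to a law within Hellinger distance $C\ell^32^{d/2}u_d$ of $\mathsf M_d$. Markov kernels contract $H$. Hence the output of step 2 has distance at most
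$$
C\ell^3\sum_{d\ge d_-}2^{d(1/2-s)}=o(1)
$$
from $\mathsf M_{d_-}$.

\emph{Step 3: the coarsest level.} Under $\mathsf M_{d_-}$, the vectors $Z_J$ of step 3 are independent of each other and of the $\eta$'s. By Lemma~\ref{lemB4}, \eqref{avg} and \eqref{small}, the squared Hellinger distance of their joint law from $\bigotimes_JN(\Phi_J,I_K/\nu_J)$ is at most
$$
C\sum_{J\text{ of depth }d_-}\Big(\frac{\ell^6}{\nu_J}+\nu_Ju_{d_-}^4\Big)\le \frac{C4^{d_-}\ell^6}{n}+C2^{d_-(1-2s)}=o(1).
$$

\emph{Step 4: the Gaussian model.} The map \eqref{haar} sends independent vectors $N(\Phi_{J'},I_K/\nu')$ and $N(\Phi_{J''},I_K/\nu'')$ to independent vectors $N(\Phi_J,I_K/\nu)$ and $N(\mu_J,I_K)$. So the output of step 4 has a law within $o(1)$ of $\bigotimes_JN(\Phi_J,I_K/\nu_J)$ at depth $d_+$.

For that law, step 5 produces white noise of level $\sqrt{2\pi/n}$, with drift $\sqrt{2m/n}\,\Phi_J$ on $\Omega_J$. This drift differs from $\Phi(f)$ by $O(u_{d_+}+1/n)$, uniformly on $[0,\pi]$. By \eqref{bin}, its law is within $o(1)$ of $Q_f$. This proves the assertion for $\mathsf K_1$.

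\emph{Step 5: the reverse direction.} Let $\mathsf T$ denote steps 2--5 of Algorithm~\ref{alg1}, and let $\mathsf S$ denote steps 1--3 of Algorithm~\ref{alg2}. We have shown that $\TV(\mathsf T\mathsf W_f,Q_f)=o(1)$.

The map $\mathsf S$ is deterministic. It recovers the input of $\mathsf T$ exactly whenever the minimizations return $a_J=G_J/\nu_J$ for all $J$ of depth $d_-$. By Step 2 and Lemma~\ref{lemB4}, this event has probability $1-o(1)$ under $\mathsf W_f$. Consequently,
$$
\TV(\mathsf SQ_f,\mathsf W_f)\le\TV(Q_f,\mathsf T\mathsf W_f)+\TV(\mathsf S\mathsf T\mathsf W_f,\mathsf W_f)=o(1).
$$

A matrix with independent $CN(0,A)$ columns is invariant in law under unitary multiplication from the right. Hence, under $\mathsf W_f$, step 4 of Algorithm~\ref{alg2} generates independent vectors $d_j\sim CN(0,A_J)$. By \eqref{bin}, their joint law is within $o(1)$ of that of $(d_1,\ldots,d_m)$ under $P_f^\circ$.

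The covariance matrices used in step 5 are functions of $d_1,\ldots,d_m$. They estimate the real matrices $f(0)$ and $f(\pi)$ with error $O_P(u_{d_-}+n^{-1/4})$. Applying Lemma~\ref{lemC1}(b) conditionally on $d_1,\ldots,d_m$, we find that the output of step 5 has a law within $o(1)$ of $P_f^\circ$. Proposition~\ref{prop1}(b) now gives the assertion for $\mathsf K_2$. $\hfill\square$

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm2}.}
Write $\alpha(P,Q)=1-H^2(P,Q)/2$ for the Hellinger affinity. Kernels contract $H$, and $H^2\le2\TV$. Hence two asymptotically equivalent experiments have asymptotically equal affinities along any sequence of pairs of parameters. In the white noise model,
\begin{equation}\label{aff}
\alpha(Q_f,Q_g)=\exp\Big\{-\frac{n}{16\pi}\int_0^\pi|\Phi(f)-\Phi(g)|^2\Big\}.
\end{equation}

Fix $A\in\HH_+$, $X\in\HH$, and a smooth real function $\chi\ne0$ supported in $[\pi/3,2\pi/3]$. Choose a smooth $f:[0,\pi]\to\HH_+$ that equals $A$ on this interval and $I$ near $0$ and $\pi$. Put $g=f+n^{-1/2}\chi X$, and extend $f$ and $g$ by conjugate symmetry and periodicity. For a suitable $M$ and all large $n$, both lie in $\mathcal F(s,M)\cap\mathcal F(3/4,M)$.

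By the hypothesis and Proposition~\ref{prop1}, we have $\alpha(P_f^\circ,P_g^\circ)-\alpha(Q_f,Q_g)\to0$. The affinity of $CN(0,A)$ and $CN(0,A+tX)$ is
$$
\frac{\{\det A\,\det(A+tX)\}^{1/2}}{\det(A+tX/2)}=1-\frac{t^2}8\tr(A^{-1}XA^{-1}X)+O(|t|^3).
$$
Taking the product over the Fourier frequencies, we obtain
$$
\alpha(P_f^\circ,P_g^\circ)\to\exp\Big\{-\frac{\tr(A^{-1}XA^{-1}X)}{16\pi}\int_0^\pi\chi^2\Big\}.
$$
By \eqref{aff}, $\alpha(Q_f,Q_g)$ converges to the same expression with $|D\Phi(A)X|^2$ in place of the trace. This proves \eqref{iso}.

Now suppose that $s\le1/2$. The functions $f=I$ and $g=(1+n^{-1/2}\cos n\omega)I$ belong to $\mathcal F(s,M)$ for a fixed $M$ and all large $n$. Their autocovariances agree at all lags below $n$, so $P_f=P_g$. By \eqref{iso} and \eqref{aff}, however, $\alpha(Q_f,Q_g)\to e^{-p/32}<1$. This is a contradiction. $\hfill\square$

\medskip
\noindent\textbf{Proof of Corollary~\ref{cor1}.}
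Existence follows from Theorem~\ref{thm1} and Lemma~\ref{lemC3}(a). By Theorem~\ref{thm2}, any admissible $\Phi$ is isometric, so $K\ge p^2$. If $K=p^2$, then $\Phi$ is a local isometry onto an open subset of Euclidean space, and the affine-invariant metric is flat. For $p\ge2$ this contradicts Lemma~\ref{lemC3}(b). $\hfill\square$

\section{Additional technical results}

Throughout this section, $s>1/2$ and $f\in\mathcal F(s,M)$.

\subsection{Random rotations}

\begin{lemma}\label{lemB1}
Let $n\le N\le2n$, and let $\Sigma=C_N(f)+E+R$ be a covariance matrix with spectrum in $[M^{-1},M]$. Suppose that $E$ is symmetric, that its blocks vanish outside $S\times S$ for a cyclic interval $S$ of length at most $3L$, and that $|R|\le CL^{1/2-s}$. Then a randomly rotated sample from $N(0,\Sigma)$ has a law within $o(1)$ of $N(0,C_N(f))$ in total variation, uniformly in $f$, $E$ and $R$.
\end{lemma}

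\noindent\textit{Proof}:
Fix $b\in(1/(2s),1)$, and put $k=\lceil N^b\rceil$, $\Sigma_0=C_N(g_k)$ and $\Sigma_1=\Sigma_0+E$. By \eqref{ar}, both $|\Sigma_0-C_N(f)|$ and $|\Sigma_1-\Sigma|$ tend to zero. In particular, $\Sigma_1$ has its spectrum in $[(2M)^{-1},2M]$. By Lemma~\ref{lemC1}(b), it suffices to compare a randomly rotated sample from $N(0,\Sigma_1)$ with $N(0,\Sigma_0)$.

Let $\Lambda(y)$ be the density of $N(0,\Sigma_1)$ with respect to $N(0,\Sigma_0)$. The identity
$$
\Sigma_1^{-1}-\Sigma_0^{-1}=-\Sigma_0^{-1}(E-E\Sigma_1^{-1}E)\Sigma_0^{-1}
$$
shows that $\Lambda(y)$ depends only on the coordinates of $\Sigma_0^{-1}y$ in $S$. Under $N(0,\Sigma_0)$, the vector $\Sigma_0^{-1}y$ is Gaussian with covariance $C_N(\psi_k)$. Its restrictions to sets at mutual cyclic distance larger than $k$ are therefore independent.

Consider the shifts by $i(k+3L)$ for $0\le i<r$, where $r=\lfloor N/(k+3L)\rfloor$. Since $N(0,\Sigma_0)$ is shift invariant, the densities $\Lambda_i$ of the shifted laws are independent and identically distributed, with mean one.

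The matrix $\Sigma_0^{-1/2}E\Sigma_0^{-1/2}$ has at most $3Lp$ nonzero eigenvalues $\lambda_j$. They satisfy $(2M^2)^{-1}\le1+\lambda_j\le2M^2$. For $\gamma=(4M^2)^{-1}$, Gaussian integration gives
$$
\EE\Lambda^{1+\gamma}=\prod_j(1+\lambda_j)^{-\gamma/2}(1-\gamma\lambda_j)^{-1/2}\le e^{CL}.
$$
By Lemma~\ref{lemC2}(a),
$$
\EE\Big|\frac1r\sum_{i<r}\Lambda_i-1\Big|^{1+\gamma}\le Cr^{-\gamma}e^{CL}\to0,
$$
because $r\ge cN^{1-b}$ and $L=O(\sqrt{\log n})$. So the mixture over these $r$ shifts is within $o(1)$ of $N(0,\Sigma_0)$. A further uniform shift turns it into the mixture over all shifts, and leaves $N(0,\Sigma_0)$ unchanged. $\hfill\square$

\subsection{Gaussian approximation of Wishart matrices}

Fix a block $J$ of depth $d\in[d_-,d_+)$, and write $A=A_J$. Let $P_0$ be the law under which $G'\sim\Wi(\nu',A)$, $G''\sim\Wi(\nu'',A)$ and $\xi\sim N(0,I_K)$ are independent. Define
$$
x'=\frac{A^{-1/2}G'A^{-1/2}-\nu'I}{\sqrt{\nu'}},\qquad
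x''=\frac{A^{-1/2}G''A^{-1/2}-\nu''I}{\sqrt{\nu''}},\qquad
w=\frac{\sqrt{\nu''}\,x'-\sqrt{\nu'}\,x''}{\sqrt\nu},
$$
and $x=(x',x'')$. The coordinates of $x$ are standardized sums of independent subexponential variables. Bernstein's inequality and \eqref{small} give
\begin{equation}\label{tail}
P_0(|x|>\ell)\le e^{-c\ell^2}.
\end{equation}
With $\hat A=G/\nu$, direct substitution in \eqref{Y} gives $Y=\hat A^{-1/2}A^{1/2}wA^{1/2}\hat A^{-1/2}$. Hence
\begin{equation}\label{Yw}
\hat A=A+O(\ell/\sqrt\nu),\qquad Y=w+O(\ell^2/\sqrt\nu)\qquad\text{on }\{|x|\le\ell\}.
\end{equation}

\begin{lemma}\label{lemB2}
Under $P_0$, the matrix $Y$ is independent of $G$, and its law does not depend on $A$. Moreover, $\zeta=\tau_J(Y)$ satisfies $\EE_0|\zeta-Y|^2\le C\ell^6/\nu$.
\end{lemma}

\noindent\textit{Proof}:
The law $\Wi(\nu,A)$ has density proportional to $(\det G)^{\nu-p}\exp\{-\tr(A^{-1}G)\}$. Put $V=G^{-1/2}G'G^{-1/2}$. The substitution $(G,V)\mapsto(G',G'')$ has Jacobian $(\det G)^p$, so the joint density factorizes. The density of $V$ is proportional to $(\det V)^{\nu'-p}\det(I-V)^{\nu''-p}$ on $0<V<I$. Thus the density of $Y$ is proportional to
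$$
\det(I+\sigma Y/\nu')^{\nu'-p}\,\det(I-\sigma Y/\nu'')^{\nu''-p},
$$
on a convex set on which $|Y|\le C\sqrt\nu$.

Let $\varrho$ be the density of $Y$ with respect to $N(0,I)$, and recall that $\sigma^2/\nu'+\sigma^2/\nu''=1$. Expanding the logarithms, we obtain $\varrho=c_Je^{\rho}$ on the support, for a constant $c_J$. Here $|\rho|\le C\ell^3/\sqrt\nu$ on $\{|Y|\le2\ell\}$, and $\rho\le C\nu$ everywhere.

By \eqref{tail} and \eqref{Yw}, the set $\{|Y|>2\ell\}$ has probability at most $e^{-c\ell^2}$ under both laws. Lemma~\ref{lemC1}(c) gives $c_J=1+O(\ell^3/\sqrt\nu)$. Splitting the integral at $|Y|=2\ell$, we get
$$
\KL(\mathrm{law}(Y),N(0,I))=\int(\varrho\log\varrho-\varrho+1)\,\dee N(0,I)\le \frac{C\ell^6}{\nu}+C\nu e^{-c\ell^2}\le\frac{C\ell^6}\nu .
$$
Now apply Lemma~\ref{lemC2}(b). $\hfill\square$

\begin{lemma}\label{lemB3}
Let $G'\sim\Wi(\nu',A_{J'})$ and $G''\sim\Wi(\nu'',A_{J''})$ be independent, and let $(G,\eta)$ be the result of merging them. Then
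$$
H^2\big(\mathrm{law}(G,\eta),\ \Wi(\nu,A_J)\otimes N(\mu_J,I_K)\big)\le C\ell^6u_d^2 .
$$
\end{lemma}

\noindent\textit{Proof}:
Write $u=u_d$ and $\mu=\mu_J$, and let $P$ be the law of $(G',G'',\xi)$ in the statement. Under $P_0$, Lemma~\ref{lemB2} and \eqref{merge} show that $\eta\sim N(0,I_K)$ is independent of $G\sim\Wi(\nu,A)$. Define $Q$ by
$$
\dee Q/\dee P_0=\exp\{\langle\mu,\eta\rangle-|\mu|^2/2\}.
$$
Under $Q$, the pair $(G,\eta)$ has exactly the target law. It therefore suffices to bound $H^2(P,Q)$.

Put $D=A^{-1/2}(A_{J'}-A_{J''})A^{-1/2}$ and $\theta=\sigma D$. Then $|D|\le Cu$, and $|\theta|\le Cn^{-\kappa}$ by \eqref{small}. Since $\nu A=\nu'A_{J'}+\nu''A_{J''}$, we have
$$
D':=A^{-1/2}A_{J'}A^{-1/2}-I=\frac{\nu''}\nu D,\qquad D'':=A^{-1/2}A_{J''}A^{-1/2}-I=-\frac{\nu'}\nu D.
$$
We work on the event $\mathcal A=\{|x|\le\ell,\ |\zeta|\le\ell,\ |\xi|\le\ell\}$.

The contribution of $G'$ to $\log(\dee P/\dee P_0)$ is
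\begin{multline*}
-\nu'\log\det(I+D')+\tr\big[\{I-(I+D')^{-1}\}(\nu'I+\sqrt{\nu'}x')\big]\\
=\sqrt{\nu'}\langle D',x'\rangle-\nu'|D'|^2/2+O(\nu u^3+\sqrt\nu\,u^2\ell).
\end{multline*}
The contribution of $G''$ is analogous. Adding the two and using \eqref{small} and \eqref{Yw}, we obtain
\begin{equation}\label{lp}
\log\frac{\dee P}{\dee P_0}=\langle\theta,w\rangle-\frac{|\theta|^2}2+O(u\ell)=\langle\theta,Y\rangle-\frac{|\theta|^2}2+O(u\ell^2).
\end{equation}

Next, \eqref{avg} and Taylor's formula give $\mu=U(A)\theta+O(\sqrt\nu\,u^2)$. By \eqref{Yw} and $|\theta|\le C\sqrt\nu\,u$, it follows that $\mu=U(\hat A)\theta+O(u\ell)$ on $\mathcal A$. The map $U(\hat A)$ is an isometry, $U(\hat A)^\top\eta=\zeta$, and $|\eta|\le2\ell$. Hence
\begin{equation}\label{lq}
\log\frac{\dee Q}{\dee P_0}=\langle\theta,\zeta\rangle-\frac{|\theta|^2}2+O(u\ell^2).
\end{equation}

Both \eqref{lp} and \eqref{lq} are bounded on $\mathcal A$, because $|\theta|\ell\to0$. By Lemma~\ref{lemB2}, the contribution of $\mathcal A$ to $H^2(P,Q)$ is thus at most
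$$
C|\theta|^2\,\EE_0|Y-\zeta|^2+Cu^2\ell^4\le Cu^2\ell^6 .
$$

It remains to treat $\mathcal A^c$. We have $P_0(\mathcal A^c)\le e^{-c\ell^2}$, and
$$
\EE_0\Big(\frac{\dee P}{\dee P_0}\Big)^2=\det(I-D'^2)^{-\nu'}\det(I-D''^2)^{-\nu''}\le C,\qquad \EE_0\Big(\frac{\dee Q}{\dee P_0}\Big)^2=e^{|\mu|^2}\le C .
$$
The Cauchy--Schwarz inequality gives $P(\mathcal A^c)+Q(\mathcal A^c)\le Ce^{-c\ell^2}$. This is negligible, since $u\ge1/n$. $\hfill\square$

\begin{lemma}\label{lemB4}
Let $A\in\mathcal K(M)$ and $\sqrt n\le\nu\le n$. Let $G\sim\Wi(\nu,A)$ and $\xi\sim N(0,I_K)$ be independent. Put $a=G/\nu$, $v=\nu^{-1/2}\Pi(a)\xi$ and $Z=\Phi(a)+v$. Then
$$
H^2\big(\mathrm{law}(Z),N(\Phi(A),I_K/\nu)\big)\le C\ell^6/\nu .
$$
With probability at least $1-e^{-c\ell^2}$, the matrix $a$ is the unique minimizer of $|Z-\Phi(\cdot)|$ over $\mathcal K(2M)$.
\end{lemma}

\noindent\textit{Proof}:
The map $\Phi$ is an injective immersion, and $\mathcal K(M)$ is a compact subset of the interior of $\mathcal K(2M)$. The tubular neighbourhood theorem provides $r_0>0$ with the following properties. On the pairs $(a,v)$ with $a$ within $r_0$ of $\mathcal K(M)$, $v$ normal at $a$ and $|v|<r_0$, the map $(a,v)\mapsto\Phi(a)+v$ is a diffeomorphism onto its image. Moreover, $a$ is the unique minimizer of $|\Phi(a)+v-\Phi(\cdot)|$ over $\mathcal K(2M)$.

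Let $\lambda$ be the measure on the normal bundle formed from the Riemannian volume $(\det a)^{-p}\dee a$ and Lebesgue measure on the normal spaces. By \eqref{iso}, Lebesgue measure on $\RR^K$ has density $1+O(|v|)$ with respect to $\lambda$ in these coordinates.

Let $\mathcal A=\{|a-A|\le C_1\ell/\sqrt\nu,\ |v|\le C_1\ell/\sqrt\nu\}$. For large $C_1$, the image of $\mathcal A$ contains the ball of radius $\ell/\sqrt\nu$ around $\Phi(A)$. Also $(a,v)\in\mathcal A$ with probability at least $1-e^{-c\ell^2}$, as in \eqref{tail}. This proves the last assertion.

Put $D=A^{-1/2}aA^{-1/2}-I$. The density of $(a,v)$ with respect to $\lambda$ is proportional to
$$
\exp\{-\nu(\tr D-\log\det(I+D))-\nu|v|^2/2\}.
$$
On $\mathcal A$, this equals $\exp\{-\nu(|D|^2+|v|^2)/2+O(\ell^3/\sqrt\nu)\}$.

On the other hand, \eqref{iso} and the orthogonality of $v$ to the range of $D\Phi(a)$ give
$$
|\Phi(a)+v-\Phi(A)|^2=|D|^2+|v|^2+O(|D|^3+|v||D|^2).
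$$
Hence the density of $N(\Phi(A),I_K/\nu)$ in the coordinates $(a,v)$ has the same form on $\mathcal A$, up to a constant factor. Apply Lemma~\ref{lemC1}(c) to this normal law and the conditional law of $Z$ given $(a,v)\in\mathcal A$, with $\varepsilon=C\ell^3/\sqrt\nu$. The conditioning changes the law of $Z$ by at most $e^{-c\ell^2}$ in total variation. $\hfill\square$

\section{Auxiliary lemmas}

\begin{lemma}\label{lemC1}
\begin{itemize}
\item[(a)] Let $h:\RR\to\mathcal K(M)$ be $2\pi$-periodic and H\"older continuous of order $s<1$ with constant at most $C$. Its Fej\'er mean $h_k$ takes values in $\mathcal K(M)$, and $\sup|h-h_k|\le Ck^{-s}$.
\item[(b)] If two covariance matrices have their spectra in $[(2M)^{-1},2M]$, then $\TV(N(0,\Sigma),N(0,\Sigma'))\le C|\Sigma-\Sigma'|$. The constant does not depend on the dimension.
\item[(c)] Let $P(\mathcal A^c),Q(\mathcal A^c)\le\beta\le1/2$. Suppose that $\dee P=c_0e^\rho\,\dee Q$ on $\mathcal A$, where $c_0$ is a constant and $|\rho|\le\varepsilon\le1$. Then $|c_0-1|\le C(\varepsilon+\beta)$ and $H^2(P,Q)\le C(\varepsilon^2+\beta)$.
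\end{itemize}
\end{lemma}

Part (a) holds because the Fej\'er kernel is a probability density whose absolute moment of order $s$ is $O(k^{-s})$. Part (b) follows from Pinsker's inequality and the formula for the Gaussian Kullback--Leibler divergence. For (c), integrate over $\mathcal A$ to bound $c_0$, and split the integral defining $H^2$ into $\mathcal A$ and $\mathcal A^c$.

\begin{lemma}\label{lemC2}
\begin{itemize}
\item[(a)] \citep{vBE65} For independent centered random variables $V_i$ and $0<\gamma\le1$, we have $\EE|\sum_iV_i|^{1+\gamma}\le2\sum_i\EE|V_i|^{1+\gamma}$.
\item[(b)] \citep{T96,BKM05} Let $Y$ have a density on a Euclidean space, and let $\tau$ be the Knothe--Rosenblatt map from its law to $N(0,I)$. Then $\EE|\tau(Y)-Y|^2\le2\KL(\mathrm{law}(Y),N(0,I))$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lemC3}
\begin{itemize}
\item[(a)] \citep{Nash56} Every smooth Riemannian manifold has a smooth isometric embedding in some Euclidean space.
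\item[(b)] \citep[Chapters IV and V]{Hel78} For the affine-invariant metric on $\HH_+$, the sectional curvature at $I$ of the plane spanned by orthonormal $X,Y\in\HH$ is $-|XY-YX|^2/4$.
\end{itemize}
\end{lemma}

\begin{thebibliography}{99}

\bibitem[Axelrod et~al.(2020)]{AGSV20} Axelrod, B., Garg, S., Sharan, V. and Valiant, G. (2020). Sample amplification: increasing dataset size even when learning is impossible. \emph{Proceedings of the 37th International Conference on Machine Learning}.

\bibitem[Berk(1974)]{B74} Berk, K.~N. (1974). Consistent autoregressive spectral estimates. \emph{Ann. Statist.} 2, 489--502.

\bibitem[Bogachev et~al.(2005)]{BKM05} Bogachev, V.~I., Kolesnikov, A.~V. and Medvedev, K.~V. (2005). Triangular transformations of measures. \emph{Sb. Math.} 196, 309--335.

\bibitem[Brown et~al.(2004)]{BCLZ04} Brown, L.~D., Carter, A.~V., Low, M.~G. and Zhang, C.-H. (2004). Equivalence theory for density estimation, Poisson processes and Gaussian white noise with drift. \emph{Ann. Statist.} 32, 2074--2097.

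\bibitem[Brown and Low(1996)]{BL96} Brown, L.~D. and Low, M.~G. (1996). Asymptotic equivalence of nonparametric regression and white noise. \emph{Ann. Statist.} 24, 2384--2398.

\bibitem[Butucea et~al.(2024)]{BMR24} Butucea, C., Meister, A. and Rohde, A. (2024). Asymptotic equivalence of locally stationary processes and bivariate white noise. arXiv:2410.05751.

\bibitem[Chau and von Sachs(2021)]{CvS21} Chau, J. and von Sachs, R. (2021). Intrinsic wavelet regression for curves of Hermitian positive definite matrices. \emph{J. Amer. Statist. Assoc.} 116, 819--832.

\bibitem[Choudhuri et~al.(2004)]{CGR04} Choudhuri, N., Ghosal, S. and Roy, A. (2004). Contiguity of the Whittle measure for a Gaussian time series. \emph{Biometrika} 91, 211--218.

\bibitem[Dai and Guo(2004)]{DG04} Dai, M. and Guo, W. (2004). Multivariate spectral analysis using Cholesky decomposition. \emph{Biometrika} 91, 629--643.

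\bibitem[Golubev et~al.(2010)]{GNZ10} Golubev, G.~K., Nussbaum, M. and Zhou, H.~H. (2010). Asymptotic equivalence of spectral density estimation and Gaussian white noise. \emph{Ann. Statist.} 38, 181--214.

\bibitem[Grama and Nussbaum(1998)]{GN98} Grama, I. and Nussbaum, M. (1998). Asymptotic equivalence for nonparametric generalized linear models. \emph{Probab. Theory Related Fields} 111, 167--214.

\bibitem[Helgason(1978)]{Hel78} Helgason, S. (1978). \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}. Academic Press.

\bibitem[Holland(1973)]{H73} Holland, P.~W. (1973). Covariance stabilizing transformations. \emph{Ann. Statist.} 1, 84--92.

\bibitem[Koml\'os et~al.(1975)]{KMT75} Koml\'os, J., Major, P. and Tusn\'ady, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131.

\bibitem[Nash(1956)]{Nash56} Nash, J. (1956). The imbedding problem for Riemannian manifolds. \emph{Ann. of Math.} 63, 20--63.

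\bibitem[Nussbaum(1996)]{N96} Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. \emph{Ann. Statist.} 24, 2399--2430.

\bibitem[Talagrand(1996)]{T96} Talagrand, M. (1996). Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 587--600.

\bibitem[von Bahr and Esseen(1965)]{vBE65} von Bahr, B. and Esseen, C.-G. (1965). Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} 36, 299--303.

\end{thebibliography}
\end{document}
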